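\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\bH{\mathbf{H}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\dist{\mathrm{dist}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{From local to global ergodicity for\\
semi-dispersing billiards in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Local Ergodic Theorem of Chernov and Sim\'anyi places a
neighborhood of a sufficient phase point of a planar semi-dispersing
billiard in one ergodic component. We prove a global theorem, and we
allow the table itself to be curved: a semi-dispersing billiard on a
surface of nonpositive curvature is ergodic, unless the table is flat,
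its walls are straight and its holonomy is finite. The walls satisfy
the same conditions as in the local theorem, and nothing is assumed
about the set where the Gaussian curvature vanishes. The main step
holds in every dimension: on a nonpositively curved table with totally
geodesic walls and arbitrary corner angles, every measurable first
integral is invariant under parallel transport.
\end{abstract}

\section{Introduction}

This paper concerns the ergodicity of billiards in which nearby
trajectories never focus, but need not diverge either. The particle
moves along geodesics of a nonpositively curved space and reflects off
walls that are flat or bent away from it. When the walls are strictly
dispersing, ergodicity in dimension two is classical. It is due to
Sinai \cite{Si} for flat tables, and to Kr\'amli, Sim\'anyi and Sz\'asz
\cite{KSS89} for surfaces without focal points.

Flat walls and flat regions bring in trajectories that never meet any
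curvature, and corners and tangencies cut the stable and unstable
manifolds of the other trajectories. The standard tool in this
situation is the Local Ergodic Theorem \cite{SC,KSS90,LW}. Its
original proof requires the Chernov--Sinai Ansatz, that is,
hyperbolicity of almost every singular trajectory. For hard balls on a
torus this difficulty was eventually overcome by Sim\'anyi \cite{Sim}.
For flat two-dimensional tables, Chernov and Sim\'anyi \cite{CS}
removed the Ansatz from the theorem.

A local theorem leaves two possibilities open. The trajectories that
avoid all curvature may have positive measure, or they may separate
different hyperbolic components. There has been recent progress on
this in two extreme cases. One is that of polygons, which have corners
but no curvature. Generic polygons are ergodic \cite{KMS}, and the
preprint \cite{OA}, which builds on Forni and Moll \cite{FM}, proves
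ergodicity for every irrational triangle. The other is that of closed
manifolds, which have curvature but no singularities. After partial
results such as \cite{W}, F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu
\cite{RRW} proved ergodicity for closed nonpositively curved surfaces
of negative Euler characteristic. They also announced it for closed
rank one manifolds, whose real-analytic case is treated in \cite{LL}.

Here we treat tables that have all these features together: corners,
tangencies, flat walls, and an interior curvature with an arbitrary
zero set. In dimension two we determine exactly which of them are
ergodic. In higher dimensions we describe all ergodic components when
the walls are totally geodesic. Our theorems include the closed case,
for which we claim no priority.

We first show that a first integral is constant on the trajectories
that hit a given curved wall. Such a wall can then be replaced by its
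chord, and the function remains a first integral. This removes all
tangencies and reduces the problem to geodesic walls, where we use an
energy estimate.

Several ideas are borrowed. The coverings by squares and the tail
bound come from \cite{SC,KSS90}, and our Lemma~\ref{LmBox} is a
version of the strip argument of \cite{CS}. The energy estimate is a
truncated Pestov identity \cite{PS}, with a truncation like those used
in virial theorems for positive commutators \cite{Mo}. Corners are
handled by a device from \cite{OA}: one bounds the energy first, and
then pairs the first integral with a copy of itself cut off along long
trajectory segments.

\section{Statement of the results}

Consider a $C^\infty$ Riemannian surface with Gaussian curvature
$K\le0$. A \emph{table} $Q$ is the compact closure of a connected open
subset of it. Its boundary is a finite, possibly empty, union of
compact $C^3$ arcs, the \emph{walls}, and $Q$ lies on one side of each
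wall. Walls meet only at their endpoints, the \emph{corners}, where
any angle is allowed, including zero. The billiard flow acts on unit
vectors over $Q$ and preserves the Liouville measure.

Let $\kappa$ be the geodesic curvature of the walls, with the sign
that is nonnegative on a convex obstacle. The table is
\emph{semi-dispersing} if $\kappa\ge0$. The tables of \cite{CS} are
the semi-dispersing tables in the plane or in a flat torus for which

\medskip\noindent
\textbf{(F)} the set $\{\kappa=0\}$ is a finite union of points and
arcs.
\medskip

To define the collision map, we add finitely many geodesic segments as
transparent walls, one for each side of the segment, and we subdivide
all walls. We do this so that walls and free paths are much shorter
than the convexity radius. All endpoints and intersection points count
as corners. The collision space $\cM$ is a union of open rectangles
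with coordinates $r$ (arc length) and $\varphi\in(-\pi/2,\pi/2)$ (the
outgoing angle, counted toward increasing $r$). The \emph{link} of
$x\in\cM$ is its geodesic up to the first contact with a wall. We call
$x$ \emph{regular} if this contact is transversal and not at a corner,
and we denote the set of other points by $\cS$. The collision map $T$
is $C^2$ on $\cM\setminus\cS$ and preserves
$d\nu=\cos\varphi\,dr\,d\varphi$.

A tangent vector $(dr,d\varphi)$ defines a scalar Jacobi field $J$
along the trajectory. Between collisions $J''=-KJ$. At a collision, up
to a common sign,
\beq\label{jac}
 J=\cos\varphi\,dr,\qquad J'_\pm=d\varphi\pm\kappa\,dr,
\eeq
where $J'_-$ and $J'_+$ are the derivatives before and after it, cf.\
\cite{CM}. Hence $|J|$ is a convex function of time.

Next we describe the tables of higher dimension. Let $N$ be a
connected $C^\infty$ Riemannian manifold of dimension $d\ge2$ with
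totally geodesic, possibly empty, boundary. Suppose that its metric
completion $\bar N$ is compact, and call $\Sigma=\bar N\setminus N$ the
corner set. We say that $N$ is a \emph{polyhedral table} if

\medskip\noindent
\textbf{(P1)} its sectional curvature is nonpositive, and the curvature
tensor $\cR$ is bounded together with $\nabla\cR$ and $\nabla^2\cR$;

\smallskip\noindent
\textbf{(P2)} $\partial N$ has finite area, and the
$\rho$-neighborhood of $\Sigma$ has volume $O(\rho^2)$.
\medskip

Every compact nonpositively curved manifold with corners and totally
geodesic faces gives an example. Reflex edges and cone singularities
of codimension two are allowed as well.

Fix $q_0\in N$. Transport vectors in parallel along loops based at
$q_0$, with the option of reflecting them in $\partial N$ whenever the
loop touches it. The closure of the resulting subgroup of $O(d)$ is
the \emph{holonomy group} $\cG$. A function on the unit tangent bundle
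is \emph{parallel} if it arises by parallel transport from a
$\cG$-invariant function on the sphere at $q_0$. Parallel functions
are clearly first integrals of the billiard flow.

We can now state our results.

\begin{theorem}\label{TmMain}
Let $Q$ be a semi-dispersing table satisfying {\rm(F)} on a surface of
nonpositive curvature. Then the billiard flow and the map $T$ are
ergodic, except when $K\equiv0$ on $Q$, $\kappa\equiv0$, and the
holonomy group is finite. In that case they are not ergodic.
\end{theorem}

\begin{theorem}\label{TmPoly}
On a polyhedral table of any dimension, every measurable first
integral of the billiard flow is parallel (mod 0). In particular, the
flow is ergodic if and only if $\cG$ is transitive on the unit sphere.
\end{theorem}

The passage from Theorem~\ref{TmPoly} to Theorem~\ref{TmMain} uses a
local statement, which needs neither the Ansatz nor (F).

\begin{theorem}\label{TmLoc}
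Let $Q$ be any semi-dispersing table on a surface of nonpositive
curvature. The trajectories hitting a given open arc of a wall on
which $\kappa>0$ belong (mod 0) to one ergodic component.
\end{theorem}

A table that has a sufficient point in the sense of \cite{CS} has a
curved wall. So Theorem~\ref{TmMain} contains the main theorem of
\cite{CS}, with the whole phase space in place of a neighborhood.

On a polyhedral table, too, a single sufficient trajectory segment
implies global ergodicity. Here a segment with velocity $v$ is called
sufficient if no nonzero parallel field $e\perp v$ along it, reflected
at collisions, satisfies $\cR(e,v)v\equiv0$. Indeed, the Lie algebra of
$\cG$ contains all transported curvature operators. So the tangent
space to the orbit $\cG v$ contains the ranges of the transported
symmetric maps $e\mapsto\cR(e,v)v$, and these span $v^\perp$. The orbit
is then open and closed in the sphere.

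One would like to have Theorem~\ref{TmPoly} for all smooth
semi-dispersing billiards. We do not prove this. Our results cover
neither curved walls in dimension $d\ge3$ nor global ergodicity for
walls that violate (F).

\section{Proof of the results}

We write $A\lesssim B$ for $A\le CB$, where $C$ does not depend on the
parameters that tend to zero or infinity.

\subsection{The local theorem}

Our starting point is a monotonicity property of $T$. Call a Lipschitz
path in $\cM$ \emph{increasing} if $r$ and $\varphi$ are weakly monotone
along it in the same sense, and \emph{decreasing} if they are weakly
monotone in opposite senses. By \eqref{jac}, $T$ maps regular
increasing paths to increasing paths. Let $[a,b]$ denote the closed box
with opposite vertices $a,b$ and sides parallel to the axes.

\begin{lemma}\label{LmBox}
If an increasing path from $a$ to $b$ consists of regular points, then
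so does $[a,b]$, and $T[a,b]\subset[Ta,Tb]$. The same holds for
decreasing paths and $T^{-1}$.
\end{lemma}

\begin{proof}
Two links issuing from an increasing path cannot cross, by the
Gauss--Bonnet formula. The links of the given path end on one wall.
They sweep a closed strip $\Pi$, bounded by the links of $a$ and $b$
and by two (possibly degenerate) arcs of walls. The strip contains no
corners and meets the walls only in those arcs.

Any other regular increasing path from $a$ to $b$ has its image in
$[Ta,Tb]$ and sweeps the same strip. Consider a uniform limit of such
paths. Its links lie in $\Pi$ and end in the compact set
$[Ta,Tb]\subset\cM$, so it is regular. Regularity is also an open
condition. The increasing paths from $a$ to $b$ form a convex set and
cover $[a,b]$, which proves the first claim. The second follows by
time reversal.
\end{proof}

\begin{lemma}\label{LmSing}
The set $\cS$ has finite length. Up to a set of zero length, it is
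covered by countably many $C^1$ arcs of negative slope. The
$\eps$-neighborhood of $\cS\cup\partial\cM$ has measure $O(\eps)$, and
the first two derivatives of $T$ at $x$ are
$O(\dist(x,\cS\cup\partial\cM)^{-3})$.
\end{lemma}

\begin{proof}
The short geodesics that pass through a corner or are tangent to a
wall form finitely many compact $C^1$ one-parameter families. The
Jacobi field of each family vanishes at the point of contact. Follow
these geodesics backward to their transversal crossings with the
walls. This gives countably many curves covering $\cS$, along which
$\int|J'_+|<\infty$, and $JJ'_+<0$ unless $J\equiv0$. By \eqref{jac}
their slopes are negative wherever their velocity is nonzero. Only
boundedly many of these geodesics leave a given point of a wall, so
$\int|dr|<\infty$. Then $\int|d\varphi|<\infty$ by \eqref{jac}.

If a square of side $2\eps$ in $\cM$ meets $\cS$, then by
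Lemma~\ref{LmBox} so does its left side or its top side. Since $\cS$
has finite length, the centers of such squares have measure $O(\eps)$.

Put $\varphi_1=\varphi(Tx)$. The implicit function theorem bounds the
first two derivatives of $T$ by $C\cos^{-3}\varphi_1$. Along vertical
lines $|d\varphi_1|\ge|d\varphi|$, so
$\dist(x,\cS\cup\partial\cM)\le\pi/2-|\varphi_1|$.
\end{proof}

Lemma~\ref{LmSing} and its time reversal also give
$\log^+\|DT^{\pm1}\|\in L^1(\nu)$. These are the hypotheses of the
theory of Katok and Strelcyn \cite[Parts I, II]{KS}, see also
\cite[Proposition~2.4]{DM}. We use the following conclusions. Almost
every $x$ with nonzero Lyapunov exponents lies on an open smooth curve
$W^s_{\rm loc}(x)$, which depends measurably on $x$. All forward
iterates are smooth on it, the lengths of its images tend to zero, and
$TW^s_{\rm loc}(x)\subset W^s_{\rm loc}(Tx)$. These curves are
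absolutely continuous: a null set meets almost every one of them in
zero length, and the points whose curves meet a zero-length subset of
a given transversal form a null set. The same holds for unstable
curves.

Let $W^s(x)$ be the union over $n$ of the components of
$T^{-n}W^s_{\rm loc}(T^nx)$ through $x$, and define $W^u(x)$ similarly.
Absolute continuity passes to these curves by iteration. For vectors
tangent to $W^s(x)$ we have $JJ'\le0$ at all future times, since
otherwise convexity of $|J|$ would prevent contraction. Thus $J$ does
not vanish, and both $|J|$ and $|J'|$ are non-increasing in time.

Fix compact boxes $U\subset U_1\subset U_2\subset\cM$, each in the
interior of the next, such that $\kappa\ge\kappa_0>0$ on $U_2$. Links
that begin or end in $U_2$ have length at least some $\tau_0>0$. Put
$\Lambda=1+2\kappa_0\tau_0$. By \eqref{jac}, every visit to $U_2$
expands divergent Jacobi fields by at least $\Lambda$, and contracts
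stable ones by at least $\Lambda$. So the exponents are nonzero almost
everywhere in $U_2$. A stable field has no zero on the next link,
whence
\beq\label{cone}
 |J'_\pm|\lesssim|J|\qquad\text{on stable curves in }U_2 .
\eeq
Therefore stable curves in $U_2$ have slopes in $[-C,-\kappa_0]$, and
unstable ones have slopes in $[\kappa_0,C]$.

We say that $W^s(x)$ is \emph{$\delta$-short} if it does not extend
over $[r(x)-\delta,r(x)+\delta]$. Let $\cS_{n,j}$ be the set of
$z\in\cS$ such that $T^{-n}z$ is defined and is the $j$th point of the
sequence $z,T^{-1}z,\dots$ to lie in $U_1$. Define
$$
 m^s(A)=\sum_{n\ge0,\ j\ge1}\Lambda^{-j}\,
 \mathrm{length}\{z\in\cS_{n,j}\colon T^{-n}z\in A\}.
$$
For fixed $j$ the sets $\cS_{n,j}$ are disjoint, so $m^s$ is a finite
measure. It has no atoms and is carried by countably many $C^1$ arcs
of negative slope. Time reversal gives a measure $m^u$, carried by arcs
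of positive slope. Our tail bound is the following.

\begin{lemma}\label{LmTail}
Let $A\subset U$ be closed and let $A^\rho$ denote its
$\rho$-neighborhood. For small $\delta$,
$$
 \nu\{x\in A\colon W^s(x)\text{ is $\delta$-short}\}
 \le C\delta\,m^s(A^{C\delta}),
$$
and likewise for $W^u$ and $m^u$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an arc of $W^s(x)$ of width at most $\delta$ joining
$x$ to an endpoint $y$. On decreasing arcs $|d\varphi|\le|J'_-|$. So
every image $T^i\gamma$ has height $O(\delta)$ and satisfies
$\int\cos\varphi\,|dr|\le\delta$. Consequently, if the box spanned by
$T^i\gamma$ meets $U_1$, then it has diameter $O(\delta)$ and lies in
$U_2$.

Almost every $x$ returns infinitely often to a subset of $U$ on which
the local stable curves have uniform size. At a late return of this
kind, the image of $\gamma$ is compactly contained in a local stable
curve. If the orbit of $y$ were regular until then, $W^s(x)$ would
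extend past $y$. Hence there is a first $n\ge0$ with $T^ny\in\cS$.

Put $B_i=[T^ix,T^iy]$ for $0\le i\le n$. Lemma~\ref{LmBox} gives
$T^{-1}B_i\subset B_{i-1}$. The two sides of $B_n$ that meet at $T^nx$
form an increasing path, and $B_n$ contains the singular point $T^ny$.
By Lemma~\ref{LmBox} again, one of these sides contains a point
$z\in\cS$. Since $T^{-n}z\in B_0\subset A^{C\delta}\subset U_1$, we have
$z\in\cS_{n,j}$ for some $j$.

At least $j$ of the boxes $B_i$ meet $U_1$ and hence lie in $U_2$. The
contraction at these visits, together with \eqref{cone} at the last of
them, gives
$$
 \int_{T^n\gamma}\big(|J|+|J'_-|\big)\lesssim\delta\Lambda^{-j}.
$$
So the height of $B_n$ is $O(\delta\Lambda^{-j})$, and so is its width
multiplied by $\cos\varphi(z)$. The point $T^nx$ lies on a vertical or
horizontal segment of this size issuing from $z$. By Fubini's theorem
and the invariance of $\nu$, the points $x$ with given $n,j$ have
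measure at most
$$
 C\delta\Lambda^{-j}\,
 \mathrm{length}\{z\in\cS_{n,j}\colon T^{-n}z\in A^{C\delta}\}.
$$
Summing over $n$ and $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TmLoc}]
Let $f$ be the indicator of a $T$-invariant set. The artificial corners
can be placed away from any given point, so it suffices to show that
$f$ is constant on $U$. Modulo null sets, $f$ is a function of the
Birkhoff averages of countably many uniformly continuous functions.
Hence it has a version $f^+$ that is constant on stable curves and a
version $f^-$ that is constant on unstable curves.

Choose $L$ so large that, for every small square $\Delta\subset U$ of
side $\delta$, a stable and an unstable curve intersect if both meet
$\Delta$ and extend $L\delta$ beyond it in both directions. Call such
curves \emph{long} for $\Delta$. Put $m=m^s+m^u$, and let $\Delta^*$ be
a concentric square of side $C\delta$. By Lemma~\ref{LmTail}, the points
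of $\Delta$ lacking one of the two long curves have measure
$O(\delta\,m(\Delta^*))$. Call $\Delta$ \emph{good} if this bound is
less than $\nu(\Delta)/2$.

For almost every $x$ we have $f^+=f^-=f(x)$ almost everywhere on
$W^u(x)$. If this curve is long for $\Delta$, absolute continuity gives
$f(x')=f(x)$ for almost every $x'$ whose stable curve is long for
$\Delta$. The same holds with the roles of the curves exchanged. Thus a
good square has a constant $c_\Delta$ such that
\beq\label{hopf}
 f(x)=c_\Delta\ \text{ for a.e.\ $x\in U$ with $W^s(x)$ or $W^u(x)$
 long for }\Delta .
\eeq
In particular
$$
 \inf_c\int_\Delta|f-c|\,d\nu\lesssim\delta\,m(\Delta^*),
$$
and for squares that are not good this inequality is trivial. So the
mollification of $f$ at scale $\delta$ has gradient
$O(\delta^{-2}m(\Delta^*))$ at the center of $\Delta$. Letting
$\delta\to0$, we see that $f$ has bounded variation in the interior of
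$U$, with $|Df|\lesssim m$.

It remains to prove $|Df|(\sigma)=0$ for a compact $C^1$ arc $\sigma$
of negative slope in the interior of $U$; positive slopes are treated
symmetrically. The measure $|Df|$ is the length measure on a set at
whose points $\{f=1\}$ has density $1/2$
\cite[Theorems 3.59, 3.61]{AFP}. An arc of positive slope meets
$\sigma$ at most once, so $m^u(\sigma)=0$. By the density theorem
\cite[Theorem 2.56]{AFP}, for almost every $x_0\in\sigma$ with respect
to length,
\beq\label{dens}
 m^u(B(x_0,\rho))+m^s(B(x_0,\rho)\setminus\sigma)=o(\rho).
\eeq

Fix such an $x_0$, and let $l$ be the tangent line to $\sigma$ there.
Take a large constant $C_1$ and a small constant $c_1$. Consider the
squares of side $c_1\rho$ centered in $B(x_0,C_1\rho)$ at distance at
least $\rho/10$ from $l$. As $\rho\to0$, \eqref{dens} shows that all
of them are good, and that $f=c_\Delta$ outside a proportion $o(1)$ of
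each. Comparing overlapping squares, we get one constant on each side
of $l$.

By Lemma~\ref{LmTail} and \eqref{dens}, the points of $B(x_0,\rho)$ with
$2C_1\rho$-short unstable curves have measure $o(\rho^2)$. The other
unstable curves have slopes in $[\kappa_0,C]$, so they cross $l$ and
are long for squares on both sides of it. By \eqref{hopf} the two
constants agree. Hence the density at $x_0$ is not $1/2$. It follows
that $Df=0$.
\end{proof}

\subsection{The energy estimate}

Let $N$ be a polyhedral table, let $M$ be its double along
$\Gamma=\partial N$ (with $M=N$ if $\Gamma$ is empty), and keep the
notation $\Sigma$ for the corner set. Billiard trajectories lift to
geodesics of $M$. Since $\Gamma$ is totally geodesic, the metric of $M$
is $C^2$ with Lipschitz second derivatives in Fermi coordinates. Along
unit speed geodesics, in parallel frames, $\cR$ is uniformly
Lipschitz, and it has a bounded second derivative away from $\Gamma$.

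If a geodesic of speed at most $2$ comes within $\rho$ of $\Sigma$, then
it is within $3\rho$ of $\Sigma$ at a nearby time that is a multiple of
$\rho$. Thus (P2) and the invariance of volume give
\beq\label{hit}
 \mathrm{vol}\Big\{(q,v)\in TM\colon |v|\le2,\
 \inf_{|t|\le t_0}\dist(q(t),\Sigma)\le\rho\Big\}\lesssim(t_0+\rho)\rho .
\eeq
In particular, the geodesic flow is complete almost everywhere.

Let $H$ and $V$ be the horizontal and vertical gradients on $TM$. The
generator of the geodesic flow is $X=v\cdot H$. Denote by
$\hat u(q,k)$, $k\in T_qM$, the unitary Fourier transform of $u(q,v)$
in $v$. It commutes with $H$, and $V\hat u=-i\,\widehat{vu}$. We write
$(\cdot,\cdot)$ and $\|\cdot\|$ for $L^2$ products and norms. The form
$$
 P(a,b)=(Ha,Vb)+(Va,Hb)
$$
therefore satisfies
\beq\label{form}
 P(\hat u,b)=2i\,(\widehat{Xu},b),\qquad
 P(a,\hat w)=-2i\,(a,\widehat{Xw}).
\eeq

For a large parameter $R$ put $\eps=1/R$,
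$\la k\ra=(1+|k|^2)^{1/2}$, and
$$
 \lambda=R+\frac{\la k\ra}{R},\quad g=\frac1{\la k\ra\lambda},\quad
 \ell=g|k|\le\eps,\quad \omega=(Rg)^{1/2},\quad
 \beta=\frac{\la k\ra^{1/2}}{\lambda}\le1 .
$$
Let $\Psi_t$ be the geodesic flow \emph{in the variables $(q,k)$}, run
for time $gt$. It preserves volume and $|k|$, and it moves $q$ with
speed $\ell$. It defines a unitary group $U_ta=a\circ\Psi_t=e^{itD}a$,
which acts on vector-valued functions by parallel transport. Put
$$
 \mu(t)=\tfrac32(1-|t|)_+^2=3\int_0^1(s-|t|)_+\,ds,\qquad
 \psi(x)=\int\mu(t)\frac{\sin tx}{t}\,dt .
$$
Then $\psi'(x)=6(x-\sin x)/x^3$ is comparable to $(1+x^2)^{-1}$. The
operator $\psi(D)$ is bounded uniformly in $R$ and moves supports in
$q$ by at most $\eps$. With $A_s=\int_{-s/2}^{s/2}U_t\,dt$ we have
\beq\label{sq}
 \psi'(D)=\int\mu(t)U_t\,dt=3\int_0^1A_s^2\,ds .
\eeq

Let $\cK e=-|k|^{-2}\cR(e,k)k$. This operator is nonnegative and
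vanishes on $k$. Decomposing vectors into parts perpendicular and
parallel to $k$, put $\bH=H^\perp+\la k\ra^{-1}H^\parallel$ and
$$
 S_Ra=\sqrt3\,\Big(A_s(\omega\bH a),\ \cK^{1/2}A_s(\omega|k|Va)\Big),
$$
regarded as a function on $[0,1]\times TM$. Errors will be measured by
$$
 [u]_0=\|\beta V\hat u\|,\qquad
 [u]^2=[u]_0^2+R\int_{\dist(q,\Gamma)\le\eps}|\beta V\hat u|^2
 +\big(D^2\psi'(D)\hat u,\hat u\big).
$$
Call $u\in L^2(TM)$ \emph{admissible} if $Xu\in L^2$ and $u$ is
supported in $\{\dist(q,\Sigma)\ge3\eps,\ |v|\le2\}$. For such $u$ the
formula for $S_R\hat u$ makes sense as a distribution on $\{k\ne0\}$.

\begin{lemma}\label{LmEn}
If $R$ is large and $u,w$ are admissible, then $S_R\hat u$ and
$S_R\hat w$ belong to $L^2$, and
\beq\label{bil}
\begin{split}
 \big|R(\psi(D)\hat u,\widehat{Xw})&+R(\widehat{Xu},\psi(D)\hat w)
 -(S_R\hat u,S_R\hat w)\big|\\
 &\lesssim\eps^2\|S_R\hat u\|\|S_R\hat w\|+\|S_R\hat u\|[w]_0
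 +[u]_0\|S_R\hat w\|+[u][w].
\end{split}
\eeq
In particular,
\beq\label{quad}
 \|S_R\hat u\|^2\lesssim R\,|(\psi(D)\hat u,\widehat{Xu})|+[u]^2 .
\eeq
\end{lemma}

\begin{proof}
It is enough to prove \eqref{bil} for smooth functions supported in
$\{\dist(q,\Sigma)\ge2\eps,\ |v|\le3\}$. Indeed, \eqref{quad} then
follows for them by taking $w=u$. By the Friedrichs lemma, an
admissible function is a limit of such functions in the graph norm of
$X$. Applying \eqref{quad} to differences lets us pass to the limit.

Put $a=\hat u$, $b=\hat w$. Consider a covector carried along an orbit
of $\Psi$, with horizontal part $h$ and vertical part $e$. In a
parallel frame, the adjoint of the Jacobi equation reads
$$
 h'=-g|k|^2\cK e,\qquad e'=-Gh,
$$
where $G$ is the derivative of the map $k\mapsto gk$. It equals $g$ on
$k^\perp$ and $g\la k\ra^{-2}-\ell^2/R$ in the direction of $k$. For two
solutions,
$$
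 (h_1\cdot\bar e_2+e_1\cdot\bar h_2)'=-2I,\qquad
 I=Gh_1\cdot\bar h_2+g|k|^2\,\cK e_1\cdot\bar e_2 .
$$
On the orbit $\sigma\mapsto\Psi_\sigma y$, let the first solution equal
$da$ at $\sigma=t$, and let the second equal $db$ at $\sigma=0$. Since
$\Psi$ preserves volume,
$$
 P(U_ta,b)-P(a,U_{-t}b)=2\int_{TM}\int_0^tI\,d\sigma\,dy .
$$
We multiply by $R\mu(t)/(2t)$, integrate in $t$, and use \eqref{form}:
\beq\label{id}
 R(\psi(D)a,\widehat{Xw})+R(\widehat{Xu},\psi(D)b)
 =\int\mu(t)\int_{TM}\frac1t\int_0^tRI\,d\sigma\,dy\,dt .
\eeq

The components $h_i^\parallel$ are constant in $\sigma$. Their
contribution to \eqref{id} is exactly
$$
 \big(\psi'(D)\,\omega\la k\ra^{-1}H^\parallel a,\
 \omega\la k\ra^{-1}H^\parallel b\big)-\big(D^2\psi'(D)a,b\big).
$$
By \eqref{sq} the first term is the corresponding part of
$(S_Ra,S_Rb)$. The second is at most $[u][w]$ in absolute value.

For the perpendicular components put $p=\omega h^\perp$ and
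$z=\omega\ell|k|e^\perp$. Then
$$
 p'=-\cK z,\qquad z'=-\ell^2p,
$$
and their part of $RI$ is $p_1\cdot\bar p_2+\ell^{-2}\cK z_1\cdot\bar z_2$.
The choice of $\lambda$ gives
\beq\label{z}
 |z|^2\le\beta^2|e|^2,\qquad \ell^{-1}|z|^2\le R\beta^2|e|^2 .
\eeq
The fundamental matrix of this system over a time $|\tau|\le1$ is
$$
 \begin{pmatrix}1+O(\ell^2\tau^2)&O(\tau)\\
 O(\ell^2\tau)&1+O(\ell^2\tau^2)\end{pmatrix}.
$$
Differentiating it in the initial time lowers the power of $\tau$ in
each remainder by one. Now let $p_i,z_i$ stand for the prescribed
values at the endpoints. The average over $\sigma\in[0,t]$ equals
\beq\label{exp}
\begin{split}
 p_1\cdot\bar p_2&+\ell^{-2}\bar\cK z_1\cdot\bar z_2\\
 &+E_0p_1\cdot\bar p_2+E_1p_1\cdot\bar z_2
 +E_2z_1\cdot\bar p_2+E_3z_1\cdot\bar z_2,
\end{split}
\eeq
where $\bar\cK$ is the mean of $\cK$ over $[0,t]$, and
$$
 E_0=O(\ell^2t^2),\qquad E_1,E_2=O(t),\qquad E_3=O(t^2).
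$$
Regard these matrices as functions of the two endpoint times on the
orbit, with partial derivatives $\partial_1,\partial_2$.
Differentiating the integrals that define them gives
$$
 \partial_iE_0=O(\ell^2t),\qquad\partial_1\partial_2E_0=O(\ell^2),\qquad
 \partial_iE_1,\ \partial_iE_2=O(1).
$$
The only jump of $\mu'$ is at $t=0$, where $E_0$ vanishes. Hence the
kernel $(1-\partial_1)(1-\partial_2)(\mu E_0)$ is $O(\eps^2)$, while
$(1-\partial_1)(\mu E_1)$ and $(1-\partial_2)(\mu E_2)$ are $O(1)$. All
of them are supported in $|t|\le1$.

Write $\omega H^\perp a=(1+iD)\tilde a$, and similarly for $b$. Then
$\|\tilde a\|\lesssim\|S_Ra\|$ by \eqref{sq} and the lower bound for
$\psi'$. Since $iD$ is differentiation along orbits, we can integrate
by parts. By \eqref{z}, the second line of \eqref{exp} contributes to
\eqref{id} at most a constant times
$$
 \eps^2\|\tilde a\|\|\tilde b\|+\|\tilde a\|[w]_0+[u]_0\|\tilde b\|
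 +[u]_0[w]_0 .
$$

The term $p_1\cdot\bar p_2$ gives exactly the $H^\perp$ part of
$(S_Ra,S_Rb)$. Expanding the two operators $A_s$, we can write the
curvature part of $(S_Ra,S_Rb)$ as
$$
 \int\mu(t)\int_{TM}\ell^{-2}\cK^\sharp z_1\cdot\bar z_2\,dy\,dt .
$$
Here $\cK^\sharp$ is the average of $\cK(\Psi_\sigma y)$ over the pairs
$(s,\sigma)$ with $0\le s\le1$ and $|\sigma|,|\sigma-t|\le s/2$. Both
$\bar\cK$ and $\cK^\sharp$ are averages that are symmetric about $t/2$
and supported in $|\sigma-t/2|\le1/2$. By Taylor's formula
$\bar\cK-\cK^\sharp=O(\ell^2)$, unless this piece of the orbit meets
$\Gamma$. If it does, the difference is $O(\ell)$ and both endpoints
lie within $\eps$ of $\Gamma$. By \eqref{z}, the resulting error is
$O([u][w])$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{TmPoly}]
It suffices to treat a bounded first integral. We lift it to $M$,
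extend it homogeneously in $v$, and multiply it by a nonzero smooth
function of $|v|$ supported in $[1,2]$. This gives a bounded invariant
function $f$ on $TM$. We will show that $Hf=0$. All limits below are
taken as $R\to\infty$. Note that $U_t\to1$ strongly. Hence
$F(D)\to F(0)$ strongly for every bounded continuous function $F$.

\medskip 1. Let $\zeta(q)$ be an $R$-Lipschitz function with values in
$[0,1]$, equal to $0$ for $\dist(q,\Sigma)\le3\eps$ and to $1$ for
$\dist(q,\Sigma)\ge4\eps$. Then $u=\zeta f$ is admissible and $u\to f$
in $L^2$. We claim that
\beq\label{small}
 \eta:=\|\psi(D)\hat u\|\to0,\qquad [u]\to0 .
\eeq
Since $\beta\to0$ pointwise, only the integral near $\Gamma$ needs an
argument.

The relevant points are covered by Fermi coordinates
$(q',z)\in\Gamma\times[-\eps,\eps]$, with bounded Jacobian. Let $F_z$
be the restriction of $f$ to the level $z$, transported to
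$TM|_\Gamma$, and set to zero where it is undefined. Being constant
along almost all geodesics, $f$ has a trace $F_0$. On a compact set of
vectors transversal to $\Gamma$, the function $F_z$ is the composition
of $F_0$ with a map that tends to the identity in $C^1$ as $z\to0$.
Since $f$ is bounded and $\Gamma$ has finite area, $F_z\to F_0$ in
$L^2$. The term in question is at most
$$
 C\|\beta V\hat F_0\|^2+CR\int_{-\eps}^{\eps}\|F_z-F_0\|^2\,dz\to0,
$$
which proves \eqref{small}. The same coordinates show that
$[w]\lesssim1$ for every admissible $w$ with $|w|\le|f|$.

\medskip 2. The function $Xu$ is $O(R)$ and is supported within $4\eps$
of $\Sigma$, so $\|Xu\|\lesssim1$ by (P2). On that set $\psi(D)\hat u$
depends only on the values of $u$ within $5\eps$ of $\Sigma$, so its
norm there is $O(\eps)$. Now \eqref{quad} gives
$\|S_R\hat u\|\lesssim1$. Put
$$
 Sa=\sqrt3\,s\,\la k\ra^{-1/2}\big(\bH a,\ |k|\cK^{1/2}Va\big).
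$$
On compact sets $\Psi_t\to\mathrm{id}$ in $C^1$ and
$\omega\to\la k\ra^{-1/2}$. Testing against smooth functions compactly
supported in $\{k\ne0\}$, we obtain the following fact.

\smallskip\noindent
($*$) If $w_R$ are admissible, $w_R\to f$ in $L^2$ and
$\|S_R\hat w_R\|\lesssim1$, then $S\hat f\in L^2$ and
$S_R\hat w_R\to S\hat f$ weakly.
\smallskip

\noindent Applied to $u$, this shows that $S\hat f\in L^2$.

\medskip 3. Next we show that $S_R\hat u$, restricted to
$\{\dist(q,\Sigma)\ge5\eps\}$, tends to $S\hat f$ strongly. On this set
its first component is $\sqrt3A_s(\omega\bH\hat f)$. It converges
because $\la k\ra^{-1/2}\bH\hat f\in L^2$, $\omega\le\la k\ra^{-1/2}$,
and $A_s\to s$ strongly.

The second component converges in the same way on each set
$\{|k|\le k_0\}$. For a parallel unit vector $e$ along an orbit put
$\theta(\sigma)=\cK(\Psi_\sigma y)e\cdot\bar e\ge0$. If
$|\sigma|\le1/2$, then
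$$
 \theta(0)\le\theta(0)+\theta(2\sigma)\le2\theta(\sigma)+C\ell^2,
$$
with $C\ell$ in place of $C\ell^2$ if the orbit meets $\Gamma$ between
$0$ and $2\sigma$. By \eqref{z}, the norm of the second component on
$\{|k|>k_0\}$ is therefore at most
$C\|S\hat f\|_{L^2(|k|>k_0)}+C[u]$. This is small when $k_0$ and $R$ are
large.

\medskip 4. Let $\tau(q,v)$ be the infimum of the values $|t|$ for which
$\dist(q(t),\Sigma)\le8\eps$. Put
$$
 \delta=\eta+\eps,\qquad w=f\cdot\min\{1,\ \tau/(\delta R)\}.
$$
The function $\tau$ is $1$-Lipschitz along geodesics, so $w$ is
admissible. By \eqref{hit}, the set $\{w\neq f\}$ has volume
$O(\delta)$. Hence
$$
 \|w-f\|\lesssim\delta^{1/2},\qquad R\|Xw\|\lesssim\delta^{-1/2},\qquad
 \|\psi(D)\hat w\|\lesssim\eta+\|w-u\|\lesssim\delta^{1/2}.
$$
Thus $[w]_0\to0$, and \eqref{quad} gives $\|S_R\hat w\|\lesssim1$. So
the right-hand side of \eqref{bil} tends to zero. On the left,
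$(\widehat{Xu},\psi(D)\hat w)=0$ because the supports are disjoint, and
$$
 R\,|(\psi(D)\hat u,\widehat{Xw})|\lesssim\eta\,\delta^{-1/2}
 \le\eta^{1/2}\to0 .
$$
We conclude that $(S_R\hat u,S_R\hat w)\to0$.

\medskip 5. The function $S_R\hat w$ vanishes within $7\eps$ of
$\Sigma$, and it tends weakly to $S\hat f$ by ($*$). By Step~3,
$(S_R\hat u,S_R\hat w)\to\|S\hat f\|^2$. Hence $S\hat f=0$, and so
$Hf=0$.

Each spherical harmonic component of the first integral is thus a
symmetric tensor field on $M$ with zero weak covariant derivative,
hence a parallel field. It is symmetric under the exchange of the two
copies of $N$, so it is invariant under the reflections at $\Gamma$.
Therefore the first integral is parallel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TmMain}]
By (F) we may assume that each wall is short, and that it is either
geodesic or has $\kappa>0$ in its interior. A wall $\gamma$ of the
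second kind and the geodesic chord joining its endpoints bound a convex
lens $L_\gamma$, which lies on the side of $\gamma$ opposite to $Q$. Glue
a separate copy of each $L_\gamma$ to $Q$ along $\gamma$, and delete the
endpoints of the walls. The result $N$ is a connected surface with
geodesic boundary, made of finitely many relatively compact pieces of
the ambient surface. Its corner set is finite, so $N$ is a polyhedral
table.

Let $f$ be the indicator of an invariant set for the billiard in $Q$.
By Theorem~\ref{TmLoc}, $f$ equals a constant $c_\gamma$ on almost all
trajectories that hit $\gamma$. Extend $f$ by the value $c_\gamma$ to all
unit vectors over $L_\gamma$. A trajectory in $N$ can enter or leave
$L_\gamma$ only through $\gamma$, and the adjacent piece of the trajectory
in $Q$ carries the value $c_\gamma$. So the extension is a first integral
of the billiard in $N$, and it is parallel by Theorem~\ref{TmPoly}.

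If there is at least one lens, this parallel function is constant over
it, and hence constant everywhere. If there is none, $N$ is $Q$ with
its corners removed. A closed subgroup of $O(2)$ is either finite or
transitive on the circle, and $\cG$ is infinite if $K\ne0$ at some
point. Theorem~\ref{TmPoly} now gives both assertions for the flow.
They carry over to $T$, because the flow is a suspension over $T$.
\end{proof}

\end{document}
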